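\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{algo}{Algorithm}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\nm}[1]{\Vert #1\Vert}

\title{Optimal Iteration-Complexity of Homotopy Proximal Newton Methods for Composite Self-Concordant Minimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

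\begin{document}
\maketitle

\begin{abstract}
This paper determines, up to absolute constants, the dimension-free oracle complexity of minimizing the sum of a self-concordant function and an arbitrary closed convex function. Let $\Delta$ bound the initial objective gap, let $B\ge\Delta$ bound its linearization at the starting point, and put $L:=2+\log_2(B/\Delta)$. The complexity is
\[
\Theta\big(\min\{\Delta,\sqrt{\Delta L}\}+\ln\ln(1/\eps)\big).
\]
The square-root term is attained by an inexact homotopy proximal Newton method that needs no problem constant, no Lipschitz condition, and no barrier property. This strengthens the linear convergence theorems of Tran-Dinh, Liang, and Toh, and the path-following bound of Dvurechensky and Nesterov. The lower bound holds for all randomized methods that use local information of any order. The same construction shows that the classical interior-point bound $O(\sqrt\nu\ln(1/\eps))$ is optimal when the barrier is a black box.

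\medskip
\noindent\textbf{Keywords:} Homotopy method; proximal Newton method; self-concordance; oracle lower bound; interior-point method.

\noindent\textbf{AMS subject classifications:} 90C25, 90C51, 90C60.
\end{abstract}

\section{Introduction}

\paragraph{Problem statement.}
We study the problem
\begin{equation}\label{eq:prob}
F^\star:=\min_{x\in\R^p}\big\{F(x):=f(x)+g(x)\big\},
\end{equation}
where $f$ is standard self-concordant and $g$ is proper, closed, and convex. Let $x^\star$ be its solution. Given $x^0\in\dom F$ and $\xi^0\in\partial g(x^0)$, we measure the difficulty of \eqref{eq:prob} by two numbers $0<\Delta\le B$ such that
\begin{equation}\label{eq:class}
F(x^0)-F^\star\le\Delta\qquad\text{and}\qquad\ip{\nabla f(x^0)+\xi^0,\,x^0-x^\star}\le B.
\end{equation}
Both conditions are affine invariant. Throughout, $L:=2+\log_2(B/\Delta)$.

\paragraph{Motivation.}
Tran-Dinh, Liang, and Toh \cite{TLT} proved that a homotopy proximal Newton method for \eqref{eq:prob} converges globally at a linear rate in two cases: when $g$ is Lipschitz continuous in the local norms of $f$, and when $f$ is a self-concordant barrier. Their results lead to two questions.
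\begin{itemize}
\item \emph{How fast can a homotopy method solve \eqref{eq:prob} when neither hypothesis holds?}
\item \emph{Can any other method, for instance an accelerated or a higher-order one, do better?}
\end{itemize}
We answer both by proving upper and lower bounds that match.

\paragraph{Examples.}
After scaling, \eqref{eq:prob} includes the covariance estimation, logistic regression, and Poisson models of \cite{TLT}. Our results also cover a ridge-regularized logistic loss under convex constraints. There $f$ is not a barrier and the subgradients of $g$ are unbounded.

\paragraph{Literature review.}
The damped Newton method \cite{NN} and its proximal version \cite{TKC15} need $O(\Delta+\ln\ln(1/\eps))$ iterations. For barriers with parameter $\nu$, path-following methods need $O(\sqrt\nu)$ iterations to halve the error \cite{NN,Nes}, and a proximal version is given in \cite{TKC14}. The method of \cite{TLT} starts near its homotopy path at a small parameter value $\tau_0$. The guarantees in \cite[Subsections 4.2 and 4.3]{TLT} are then of order
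\begin{equation}\label{eq:old}
\frac{L_g}{\tau_0}\ln\frac1\eps\qquad\text{and}\qquad\frac{\sqrt\nu+\bar c_0}{\tau_0}\ln\frac1\eps,
\end{equation}
where $L_g$ is the Lipschitz constant of $g$ and $\bar c_0$ bounds the dual local norm of $\xi^0$.

The best general upper bound we know is due to Dvurechensky and Nesterov \cite{DN}. For $g=0$ and large $\Delta$, their path-following scheme reaches the region of quadratic convergence in $O(\sqrt{\Delta\ln(D_0\Delta)})$ iterations, where $D_0$ is the diameter of the initial level set in the local norm at $x^0$.

Known lower bounds for barrier methods, such as \cite{AGV,NT}, concern methods that take short steps or stay near the central path. Oracle lower bounds for second-order methods are known for functions with Lipschitz Hessian \cite{ASS}. We know of no earlier oracle lower bound that matches the complexity of self-concordant minimization or of barrier methods.

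\paragraph{Our approach.}
We follow a homotopy path by bisecting its parameter interval. Each rejected interval is charged to a decrease of $F$ along the path. The trade-off between step size and objective decrease comes from \cite{DN}; see \cite{NN08} for related estimates of path length. Bisection lets us use this trade-off on a nonsmooth path.

The lower bound uses a chain of coupled variables, as in \cite{NY} and \cite[Section 2.1]{Nes}. The chain is hidden along random directions, as in \cite{CDHS,WS}, and turned into a barrier by perspective transformations, in the spirit of \cite[Chapter 5]{NN}. The new ingredient is a chain of arbitrary length whose barrier parameter stays $O(n^2)$, although $\Omega(n)$ links must be discovered for each halving of the error.

\paragraph{Our contribution.}
We prove the following results.
\begin{itemize}
\item[(a)] An inexact homotopy proximal Newton method solves \eqref{eq:prob} with $O(\sqrt{\Delta L}+L+\ln\ln(1/\eps))$ subproblems, for every $g$ (Theorem~\ref{th:upper}).
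\item[(b)] In the two settings of \cite{TLT}, the same method replaces \eqref{eq:old} by $O(L_g/\tau_0)$ and $O((\sqrt\nu+\bar c_0)\ln(2/\tau_0))$, plus an additive $O(\ln\ln(1/\eps))$ (Corollary~\ref{co:old}).
\item[(c)] The oracle complexity of \eqref{eq:prob} is $\Theta(\min\{\Delta,\sqrt{\Delta L}\}+\ln\ln(1/\eps))$ over the whole range $1\le\Delta\le B\le\infty$ (Theorem~\ref{th:minimax}).
\item[(d)] The oracle complexity of linear optimization with a $\nu$-self-concordant barrier is $\Theta(\sqrt\nu\ln(1/\eps))$ (Theorem~\ref{th:barrier}).
\end{itemize}
For $g=0$ and $\Delta\ge1$ one may take $B=O(D_0\Delta)$, so in that case (a) is a modest sharpening of \cite{DN}. The main results are the lower bounds in (c) and (d).

\paragraph{Paper organization.}
Section~\ref{sec:prelim} fixes the notation and the oracle model. Section~\ref{sec:alg} describes the algorithm, and Section~\ref{sec:upper} states its complexity. Section~\ref{sec:lower} gives the lower bounds. The proofs are in the appendices.

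\section{Preliminaries: Self-concordance and local oracles}\label{sec:prelim}

\subsection{Basic notation and concepts}
We write $\nm{\cdot}$ for the Euclidean norm and $[a]_+:=\max\{a,0\}$. All constants hidden in $O$, $\Omega$, and $\Theta$ are absolute.

A closed convex function $f$ with open domain is \emph{standard self-concordant} if it is $C^3$ there and $|\nabla^3f(x)[v,v,v]|\le2\nm v_x^3$, where $\nm v_x:=\ip{\nabla^2f(x)v,v}^{1/2}$. It is a \emph{$\nu$-self-concordant barrier} ($\nu\ge1$) if also $\ip{\nabla f(x),v}^2\le\nu\nm v_x^2$. Both properties are preserved by affine substitutions and sums, and barrier parameters add. The Hessian is positive definite whenever $\dom f$ contains no line. The dual local norm is $\nm\cdot_x^*$.

We use the following standard facts \cite[Sections 4.1 and 4.2]{Nes}. For $x,y\in\dom f$ and $\rho:=\nm{y-x}_x$,
\begin{equation}\label{eq:S1}
\begin{gathered}
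\ip{\nabla f(y)-\nabla f(x),y-x}\ge\frac{\rho^2}{1+\rho},\\
f(y)\ge f(x)+\ip{\nabla f(x),y-x}+\rho-\ln(1+\rho).
\end{gathered}
\end{equation}
If $x\in\dom f$ and $\rho<1$, then $y\in\dom f$ and
\begin{equation}\label{eq:S2}
(1-\rho)\nm v_x\le\nm v_y\le(1-\rho)^{-1}\nm v_x .
\end{equation}
The dual norms satisfy the same inequalities. Integrating \eqref{eq:S2} gives
\begin{align}
\nm{\nabla f(y)-\nabla f(x)-\nabla^2f(x)(y-x)}_x^*&\le\frac{\rho^2}{1-\rho},\label{eq:S3}\\
\big|f(y)-f(x)-\ip{\nabla f(x),y-x}-\tfrac12\rho^2\big|&\le\frac{\rho^3}{3(1-\rho)}.\label{eq:S4}
\end{align}
A $\nu$-self-concordant barrier satisfies
\begin{equation}\label{eq:S5}
\ip{\nabla f(x),y-x}\le\nu\qquad\text{for all }x,y\in\dom f.
\end{equation}

\subsection{Fundamental assumption}
\begin{assumption}\label{as:A}
The function $f$ is standard self-concordant with positive definite Hessian, $g$ is proper, closed, and convex, and \eqref{eq:prob} has a solution $x^\star\in\dom F$.
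\end{assumption}
This is our standing assumption. An \emph{$\eps$-solution} is a point $x$ with $F(x)-F^\star\le\eps$.

\subsection{Local oracles}
A method knows $g$, $x^0$, $\xi^0$, and the parameters of the problem class. It may be randomized and may perform any measurable computation. It learns about $f$ only through oracle calls. A call at $x\in\R^p$ returns the \emph{germ} of $f$ at $x$, that is, the class of extended-valued functions that agree with $f$ near $x$. The germ determines whether $x\in\dom f$, the value $f(x)$, and all derivatives that exist. Our upper bounds use only gradients and Hessians.

We also consider stronger calls. A call of \emph{width $w$} names $w$ points and returns the germs at all points of their affine hull. An ordinary call has width one. Width two suffices for an exact line search, and width $w$ covers $w$ parallel calls.

\section{A Bisection Homotopy Proximal Newton Framework}\label{sec:alg}

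\subsection{Parametrization of the optimality condition}
Let $h:\dom g\to\R$ be such that $g+h$, extended by $+\infty$, is closed and convex, and such that $F+h$ has a minimizer. For $t\in[0,1]$ put $g_t:=g+th$ and $F_t:=f+g_t$. By \eqref{eq:S1}, both $F_0$ and $F_1$ are coercive. Hence $F_t=(1-t)F_0+tF_1$ has a unique minimizer $x_t^*$, characterized by
\begin{equation}\label{eq:opt}
-\nabla f(x_t^*)\in\partial g_t(x_t^*).
\end{equation}
We follow this path from $t=1$ to $x_0^*=x^\star$. A point $x$ is \emph{centered at $t$} if $\nm{x-x_t^*}_{x_t^*}\le1/20$.

Two choices of $h$ are of interest:
\begin{align}
h(x)&:=-\ip{\nabla f(x^0)+\xi^0,x},\label{eq:h1}\\
h(x)&:=(\tau_0^{-1}-1)\big(g(x)-\ip{\xi^0,x}\big),\qquad\tau_0\in(0,1).\label{eq:h2}
\end{align}
With \eqref{eq:h1} we have $x_1^*=x^0$, so no preliminary phase is needed. Linear perturbations of this kind are classical \cite{DN,Nes}, and \cite[Section 5]{TLT} uses one for initialization. The choice \eqref{eq:h2} gives the main path of \cite{TLT}, with $1/\tau=1+t(\tau_0^{-1}-1)$.

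\subsection{Inexact proximal Newton scheme}
For $x\in\dom f$ and $s\in[0,1]$, let $\bar y$ minimize the model
\begin{equation}\label{eq:model}
\Pc(y):=f(x)+\ip{\nabla f(x),y-x}+\tfrac12\nm{y-x}_x^2+g_s(y).
\end{equation}
We call $y$ a \emph{$\delta$-step from $x$ for $s$} if $\Pc(y)-\Pc(\bar y)\le\delta^2/2$. This is the accuracy criterion of \cite{TKC14,TLT}. By strong convexity, it implies $\nm{y-\bar y}_x\le\delta$.

\subsection{The algorithm}
\begin{algo}[Bisection homotopy proximal Newton method]\label{alg}\ 
\begin{description}
\item[Stage 1 (Initialization).] Take $x$ centered at $1$; for \eqref{eq:h1}, take $x:=x^0$. Put the interval $[0,1]$ on an empty stack.
\item[Stage 2 (Bisection).] While the stack is nonempty, remove its top interval $[s,t]$ and compute a $\frac1{100}$-step $y$ from $x$ for $s$.
\begin{itemize}
\item If $\nm{y-x}_x\le\frac18$, \emph{accept} the interval and set $x:=y$.
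\item Otherwise \emph{reject} it, and push first $[s,\frac{s+t}2]$ and then $[\frac{s+t}2,t]$.
\end{itemize}
\item[Stage 3 (Refinement).] For $j=0,1,\dots$, replace $x$ by a $\beta_j^2$-step from $x$ for $0$, where $\beta_j:=0.4\cdot8^{-2^j}$.
\end{description}
\end{algo}

\section{Convergence and iteration-complexity analysis}\label{sec:upper}

\subsection{Complexity for a general regularizer}
The next theorem is proved in Appendix~\ref{ap:upper}.

\begin{theorem}\label{th:upper}
Let $0<\Delta\le B$ satisfy
\begin{equation}\label{eq:classh}
F(x_1^*)-F^\star\le\Delta\qquad\text{and}\qquad h(x^\star)-h(x_1^*)\le B.
\end{equation}
For the choice \eqref{eq:h1}, these are the conditions \eqref{eq:class}. Then Stage 2 of Algorithm~\ref{alg} ends at a point centered at $0$ after solving at most
\[
289\sqrt{\Delta L}+2L
\]
subproblems. For $0<\eps\le1/4$, a further $\lceil\log_2\log_2(1/\eps)\rceil$ steps of Stage 3 give $F(x)-F^\star\le\eps$ and $\nm{x-x^\star}_{x^\star}\le\eps$.
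\end{theorem}

The algorithm does not use $\Delta$ or $B$. If $\Delta\ge1$ and $B=O(\Delta)$, Stage 2 costs $O(\sqrt\Delta)$, with no logarithmic factor.

\subsection{Complexity under a Lipschitz or a barrier condition}
The following result improves \eqref{eq:old} on the same path and from the same starting neighborhood. Its proof is in Appendix~\ref{ap:old}.

\begin{corollary}\label{co:old}
Run Algorithm~\ref{alg} with the choice \eqref{eq:h2}.
\begin{itemize}
\item[(a)] If $\nm\xi_x^*\le L_g$ for all $x,y\in\dom F$ and $\xi\in\partial g(y)$, then Stage 2 solves at most $1+208L_g/\tau_0$ subproblems.
\item[(b)] If $f$ is a $\nu$-self-concordant barrier and $\nm{\xi^0}_{x_t^*}^*\le\bar c_0$ for all $t$, then Stage 2 solves at most $1+52(\sqrt\nu+\bar c_0)\log_2(8/\tau_0)$ subproblems.
\end{itemize}
\end{corollary}

\section{Lower bounds and optimality}\label{sec:lower}

\subsection{A family of hard barriers}
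Both lower bounds come from slices of one family of cones, constructed in Appendix~\ref{ap:hard}. Points are written $z=(\alpha,\zeta,y)$, where $\alpha$ and $\zeta$ are scalars.

\begin{proposition}\label{pr:hard}
Let $n\ge200$, $N\ge0$, and $w\ge1$ be integers, and put $\theta:=10^4n^2$. In a dimension polynomial in $n,N,w$, there is a finite family of $6\theta$-self-concordant barriers $b_U$ on open convex cones $\Kc_U\subset\{\alpha>0,\zeta>0\}$ with the following properties.
\begin{itemize}
\item[(a)] We have $b_U=-2\theta\ln(\alpha\zeta r_U)$, where $r_U$ is smooth and concave and $0<r_U\le\theta(\alpha+\zeta)$ on $\Kc_U$. The ratio $\nm y/(\alpha+\zeta)$ is bounded on $\Kc_U$.
\item[(b)] The point $z^0:=(1,1,0)$ lies in $\Kc_U$, $r_U(z^0)\ge n^2$, and $\nabla b_U(z^0)=-(\theta_1,\theta_2,0)$ with $\theta_1,\theta_2\in[2\theta,4\theta]$ independent of $U$. The cone contains a ray $z^0+\R_+v_U$ with $v_U=(1,0,y_U)$ for some $y_U$.
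\item[(c)] Let $U$ be uniformly random. Suppose that a method adaptively names $N$ linear subspaces of dimension at most $w$, receives the germs of $b_U$ at their nonzero points, and outputs $z$. With probability at least $3/4$,
\begin{equation}\label{eq:slow}
z\notin\Kc_U\qquad\text{or}\qquad\ln(\alpha/\zeta)<7+68N/n.
\end{equation}
\end{itemize}
\end{proposition}

Thus $\alpha/\zeta$ is unbounded on $\Kc_U$, but a method needs $\Omega(n)$ calls per unit increase of its logarithm.

\subsection{The complexity of composite self-concordant minimization}
Consider all instances, in all dimensions, that satisfy Assumption~\ref{as:A} and \eqref{eq:class}. Let $\Nc(\Delta,B,\eps)$ be the least $N$ for which some method with at most $N$ ordinary calls returns an $\eps$-solution with probability at least $1/2$ on every such instance. Our main theorem is proved in Appendix~\ref{ap:minimax}.

\begin{theorem}\label{th:minimax}
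There is an absolute constant $\eps_0>0$ such that, for all $1\le\Delta<\infty$, $\Delta\le B\le\infty$, and $0<\eps\le\eps_0$,
\[
\Nc(\Delta,B,\eps)=\Theta\Big(\min\Big\{\Delta,\sqrt{\Delta\big(2+\log_2(B/\Delta)\big)}\Big\}+\ln\ln\frac1\eps\Big).
\]
The upper bound is attained by deterministic proximal Newton methods. The lower bound holds already for $g=0$.
\end{theorem}

So Algorithm~\ref{alg} is optimal when $L\le\Delta$, and the damped proximal Newton method is optimal when $L\ge\Delta$. In particular, the classical term $O(\Delta)$ cannot be improved as a function of $\Delta$ alone, and the logarithm in \cite{DN} cannot simply be deleted.

\subsection{The complexity of barrier methods}
Let $b$ be a $\nu$-self-concordant barrier with bounded domain, available through the oracle. The method is given the analytic center $x^0=\arg\min b$ and a vector $c$, normalized by $\ip{c,x^0}-c^\star=1$, where $c^\star:=\inf_{x\in\dom b}\ip{c,x}$. It must find $x\in\dom b$ with $\ip{c,x}-c^\star\le\eps$, with probability at least $1/2$. The next result is proved in Appendix~\ref{ap:barrier}.

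\begin{theorem}\label{th:barrier}
For $\nu\ge4\cdot10^9$ and $0<\eps\le e^{-14}$, the optimal worst-case number of calls for this task is $\Theta(\sqrt\nu\ln(1/\eps))$. The lower bound holds for calls of any width $w$, in a dimension polynomial in $\nu$, $\ln(1/\eps)$, and $w$.
\end{theorem}

\begin{remark}
We have not optimized the constants. The dimension of the hard instances grows with the parameters, and we do not determine the complexity in a fixed dimension. The results also leave room for faster methods that exploit the formula of a particular barrier, such as the logarithmic barrier of a linear program.
\end{remark}

\appendix

\section{Convergence and iteration-complexity analysis of Algorithm~\ref{alg}}

We begin with two lemmas on a single step. The first is of a standard type; compare \cite{TKC14,TLT}.

\begin{lemma}\label{le:step}
Let $\bar y$ minimize \eqref{eq:model}, and put $\rho:=\nm{x-x_s^*}_x$ and $\lambda:=\nm{\bar y-x}_x$.
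\begin{itemize}
\item[(a)] If $\rho<1$, then $\nm{\bar y-x_s^*}_x\le\rho^2/(1-\rho)$.
\item[(b)] If $\lambda<1/2$, then $\nm{\bar y-x_s^*}_{\bar y}\le\lambda^2/(1-2\lambda)$.
\end{itemize}
\end{lemma}

\begin{proof}
The vector $v:=-\nabla f(x)-\nabla^2f(x)(\bar y-x)$ lies in $\partial g_s(\bar y)$. By \eqref{eq:opt} and the monotonicity of $\partial g_s$,
\begin{equation}\label{eq:mono}
\ip{v+\nabla f(x_s^*),\bar y-x_s^*}\ge0.
\end{equation}
This can be rewritten as
\[
\nm{\bar y-x_s^*}_x^2\le\ip{\nabla f(x_s^*)-\nabla f(x)-\nabla^2f(x)(x_s^*-x),\,\bar y-x_s^*},
\]
so (a) follows from \eqref{eq:S3}.

For (b), put $\rho':=\nm{\bar y-x_s^*}_{\bar y}$. By \eqref{eq:mono} and \eqref{eq:S1}, we have $\ip{v+\nabla f(\bar y),\bar y-x_s^*}\ge\rho'^2/(1+\rho')$. By \eqref{eq:S3} and \eqref{eq:S2}, we have $\nm{v+\nabla f(\bar y)}_{\bar y}^*\le\lambda^2/(1-\lambda)^2$. Hence $\rho'/(1+\rho')\le\lambda^2/(1-\lambda)^2$, which is (b).
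\end{proof}

\begin{lemma}\label{le:test}
Let $y$ be a $\frac1{100}$-step from $x$ for $s$.
\begin{itemize}
\item[(a)] If $\nm{y-x}_x\le1/8$, then $y$ is centered at $s$.
\item[(b)] If $x$ is centered at $t$ and $\nm{x_s^*-x_t^*}_{x_t^*}\le1/25$, then $\nm{y-x}_x\le1/8$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Here $\lambda\le0.135$, so Lemma~\ref{le:step}(b) gives $\nm{\bar y-x_s^*}_{\bar y}\le0.025$. By \eqref{eq:S2}, $\nm{y-\bar y}_{\bar y}\le0.01/0.865<0.012$. Using \eqref{eq:S2} again, $\nm{y-x_s^*}_{x_s^*}\le0.037/0.975<1/20$.

(b) By \eqref{eq:S2}, $\rho\le(0.05+0.04)/0.95<0.1$. Lemma~\ref{le:step}(a) gives $\lambda\le\rho+\rho^2/(1-\rho)<1/9$. Finally, $1/9+1/100<1/8$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:upper}: Complexity for a general regularizer}\label{ap:upper}

\emph{Step 1: The invariant.}
Whenever $[s,t]$ is on top of the stack, the stacked intervals tile $[0,t]$ and $x$ is centered at $t$. This follows by induction from Lemma~\ref{le:test}(a). In particular, $x$ is centered at $0$ when the stack becomes empty. The tested intervals are distinct dyadic intervals, and their number is one plus twice the number of rejections. By Lemma~\ref{le:test}(b), every rejected interval satisfies
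\begin{equation}\label{eq:rej}
\nm{x_s^*-x_t^*}_{x_t^*}>1/25.
\end{equation}

\emph{Step 2: The cost of a rejection.}
Put $\ell(t):=-h(x_t^*)$ and let $s<t$. By \eqref{eq:opt},
\[
g_t(x_s^*)\ge g_t(x_t^*)-\ip{\nabla f(x_t^*),x_s^*-x_t^*},
\]
and the same holds with $s$ and $t$ exchanged. Adding the two inequalities gives
\[
(t-s)\big(\ell(t)-\ell(s)\big)\ge\ip{\nabla f(x_t^*)-\nabla f(x_s^*),x_t^*-x_s^*}.
\]
Thus $\ell$ is nondecreasing. By \eqref{eq:S1} and \eqref{eq:rej}, a rejected interval satisfies
\begin{equation}\label{eq:energy}
(t-s)\big(\ell(t)-\ell(s)\big)>1/650.
\end{equation}
Moreover, $F_s(x_t^*)\ge F_s(x_s^*)$ means that $F(x_t^*)-F(x_s^*)\ge s(\ell(t)-\ell(s))$. Put $J:=\lceil\log_2(B/\Delta)\rceil$ and $W(t):=F(x_t^*)+2^{-J}\ell(t)$. Then
\begin{equation}\label{eq:W}
W(t)-W(s)\ge(s+2^{-J})\big(\ell(t)-\ell(s)\big)\ge0,\qquad W(1)-W(0)\le2\Delta.
\end{equation}

\emph{Step 3: Counting rejections.}
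Split $[0,1]$ into the $J+1$ blocks $[0,2^{-J}]$ and $[2^{-j},2^{1-j}]$, $1\le j\le J$. Apart from the $J$ intervals $[0,2^{-j}]$ with $0\le j<J$, every dyadic interval lies in a block. Say that such an interval $[s,t]$ has depth $i$ if its length is $2^{-i}$ times the length of its block.

The length of that block is at most $s+2^{-J}$. By \eqref{eq:energy} and \eqref{eq:W}, a rejected interval of depth $i$ therefore has $W(t)-W(s)>2^i/650$. There are $(J+1)2^i$ intervals of depth $i$, and their interiors are disjoint. So the number of rejections is at most
\[
J+\sum_{i\ge0}\min\big\{(J+1)2^i,\ 1300\,\Delta\,2^{-i}\big\}\le J+4\sqrt{1300\,\Delta(J+1)}.
\]
For the last inequality, split the sum where the two terms cross and bound the two geometric series. Since $J+1\le L$ and $8\sqrt{1300}<289$, the bound for Stage 2 follows.

\emph{Step 4: Refinement.}
We have $\beta_0=1/20$ and $\beta_{j+1}=2.5\beta_j^2$. Suppose that $\nm{x-x^\star}_{x^\star}\le\beta_j$, and let $y$ be the next iterate. Then $\nm{x-x^\star}_x\le\beta_j/0.95$, and Lemma~\ref{le:step}(a) gives
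\[
\nm{y-x^\star}_x\le\frac{\beta_j^2}{0.95\cdot0.9}+\beta_j^2\le2.17\beta_j^2.
\]
By \eqref{eq:S2}, $\nm{y-x^\star}_{x^\star}\le\beta_{j+1}$. Both $\nm{y-x}_x$ and $\nm{x^\star-x}_x$ are at most $1.2\beta_j$. Applying \eqref{eq:S4} at $y$ and at $x^\star$, and using $\Pc(y)\le\Pc(x^\star)+\beta_j^4/2$, we get
\[
F(y)-F^\star\le\frac{\beta_j^4}2+\frac{2(1.2\beta_j)^3}{3\cdot0.94}\le\beta_{j+1}.
\]
Finally, $\beta_j\le\eps$ once $j\ge\log_2\log_2(1/\eps)$.\qed

\subsection{Proof of Corollary~\ref{co:old}: The Lipschitz and barrier cases}\label{ap:old}
Put $K:=\tau_0^{-1}-1$ and $\pi_t:=1+tK$. Condition \eqref{eq:opt} says that
\[
d_t:=-\big(\nabla f(x_t^*)+\xi^0\big)/\pi_t\in\partial g(x_t^*)-\xi^0.
\]
As in \cite[Appendix B]{TLT}, write
\[
\nabla f(x_t^*)-\nabla f(x_s^*)=-\pi_s(d_t-d_s)-K(t-s)d_t
\]
and pair this with $x_t^*-x_s^*$. The monotonicity of $\partial g$ and \eqref{eq:S1} give $\rho/(1+\rho)\le K(t-s)\nm{d_t}_{x_t^*}^*$ for $\rho:=\nm{x_s^*-x_t^*}_{x_t^*}$. By \eqref{eq:rej}, a rejected interval of length $2^{-i}$ satisfies
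\[
2^i<26K\nm{d_t}_{x_t^*}^*.
\]

(a) Here $\nm{d_t}_{x_t^*}^*\le2L_g$, so $2^i<52KL_g$. There are at most $104KL_g$ such dyadic intervals.

(b) Put $\Gamma:=\sqrt\nu+\bar c_0$, so that $\nm{d_t}_{x_t^*}^*\le\Gamma/\pi_t$. Writing $t=j2^{-i}$, we obtain $2^i+jK<26K\Gamma$. Hence $j<26\Gamma$ and $2^i<26\Gamma/\tau_0$. The levels with $2^i\le26\Gamma$ contain at most $52\Gamma$ intervals in total. At most $1+\log_2(1/\tau_0)$ other levels contribute, each with at most $26\Gamma$ rejections. So there are at most $26\Gamma\log_2(8/\tau_0)$ rejections.

In both cases, the number of subproblems is one plus twice the number of rejections.\qed

\section{Construction and analysis of the hard instances}\label{ap:hard}

Fix $n\ge200$, and put $\kappa:=1+1/n$ and $\bar a:=5n$. The first lemma constructs one link of the chain.

\begin{lemma}\label{le:link}
There are a smooth standard self-concordant function $\Phi:\R^2\to\R$ and numbers $q,G,H$ with
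\[
e^{-34/n}\le q<1,\qquad0<G\le6n,\qquad n^2\le H\le177n^2,
\]
such that $\Phi(\bar a,\bar a)=(1-q)(G\bar a-H)$ and
\begin{align}
\Phi(a,a')&=\kappa^2a^2+a'^2\qquad\text{whenever }\kappa|a|+|a'|\le1,\label{eq:L1}\\
\Phi(a,a')&\ge a^2/n,\label{eq:L2}\\
\Phi(a,a')&\ge G(a-qa')-(1-q)H+(a-\bar a)^2/n.\label{eq:L3}
\end{align}
\end{lemma}

\begin{proof}
Let $\eta_0(t)$ equal $\max\{n^{-1/2},t+3\}$ for $t\le-2$, equal $1$ on $[-2,2]$, and equal $\min\{\sqrt n,t-1\}$ for $t\ge2$. Let $\eta$ be its convolution with a smooth probability density supported in $[-1,1]$. Define $\phi$ by $\phi(0)=\phi'(0)=0$ and $\phi''=\eta^{-2}$. Since $0\le\eta'\le1$, we have $|\phi'''|\le2(\phi'')^{3/2}$.

Clearly $1/n\le\phi''\le n$, with $\phi''=1$ on $[-1,1]$ and $\phi''=n$ on $(-\infty,-4]$. Since $\eta(t)\ge\eta_0(t-1)$, we also have $\phi''\le1$ on $[0,3]$ and $\phi''(t)\le(t-2)^{-2}+1/n$ for $t\ge3$. Therefore
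\[
T:=-\phi'(-5)\in[n,5n],\qquad S:=\phi'(10n+5)\in[10,15].
\]
Define
\[
\Phi(a,a'):=\phi(a'+\kappa a)+\phi(a'-\kappa a),\qquad G:=\kappa(T+S),\qquad q:=(T-S)/G.
\]
Then $\Phi$ is standard self-concordant, \eqref{eq:L1} holds, and $G\le6n$. Moreover,
\[
\frac1{n+1}\le1-q\le\ln\frac1q\le\frac1n+\frac{2S}{T-S}\le\frac{34}n.
\]
We have $\nabla^2\Phi\succeq(2/n)I$, which gives \eqref{eq:L2}.

At $(\bar a,\bar a)$, the two arguments of $\phi$ are $10n+5$ and $-5$, so $\nabla\Phi(\bar a,\bar a)=(G,-qG)$. Define $H$ by $\Phi(\bar a,\bar a)=(1-q)(G\bar a-H)$. Strong convexity gives
\[
\Phi(a,a')\ge G(a-qa')-(1-q)H+\tfrac1n\big[(a-\bar a)^2+(a'-\bar a)^2\big],
\]
which implies \eqref{eq:L3}. At $a=a'=0$, it gives $(1-q)H\ge50n$, so $H\ge n^2$. Finally,
\[
(1-q)H\le(1-q)G\bar a=(10n+5)S+5T\le176n,
\]
so $H\le176n(n+1)\le177n^2$.
\end{proof}

We now join the links. Put
\[
M:=2N+n,\qquad R:=150n^{3/2},\qquad d:=\lceil32wR^2\ln(8wM^2)\rceil.
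\]
The index $U=(u_1,\dots,u_M)$ consists of unit vectors $u_i\in\{\pm d^{-1/2}\}^d$. The variable is $z=(\alpha,\zeta,y_1,\dots,y_M)$ with $y_i\in\R^d$. For $1\le i\le M$ put
\[
a_i:=\ip{u_i,y_i},\qquad y_i^\perp:=y_i-a_iu_i.
\]
At the two ends of the chain put $a_0=a_{M+1}:=\bar a(\alpha-\zeta)$ and $y_0^\perp=y_{M+1}^\perp:=0$. For $0\le i\le M$ put
\[
\mu_i:=\alpha+q^{-2i}\zeta,\qquad m_i:=q^i\mu_i=q^i\alpha+q^{-i}\zeta.
\]
With $V:=G\bar a-H>0$, define for $\alpha,\zeta>0$
\begin{align}
P_i(z)&:=m_i\left[\Phi\Big(\frac{a_i}{\mu_i},\frac{a_{i+1}}{\mu_i}\Big)+\frac{\kappa^2\nm{y_i^\perp}^2+\nm{y_{i+1}^\perp}^2}{\mu_i^2}\right],\label{eq:Pi}\\
r_U(z)&:=V\alpha+n^2\sqrt{\alpha\zeta}-\sum_{i=0}^MP_i(z).\label{eq:r}
\end{align}
Each $P_i$ is the perspective of a convex function, composed with a linear map. So $r:=r_U$ is smooth, concave, and positively homogeneous. Let $\Kc_U:=\{\alpha>0,\zeta>0,r>0\}$. Put $b_U:=-2\theta\ln(\alpha\zeta r)$ on $\Kc_U$, and $b_U:=+\infty$ elsewhere.

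The next lemma is the key estimate. Part (a) makes the barrier parameter independent of the length of the chain. Part (b) shows that one undiscovered direction $u_j$ limits $\alpha/\zeta$.

\begin{lemma}\label{le:key}
Let $z\in\Kc_U$.
\begin{itemize}
\item[(a)] We have $r(z)\le\theta m_i$ for $0\le i\le M$, and $\nm{y_i}\le R\mu_i$ for $1\le i\le M$.
\item[(b)] If $|a_j|\le\mu_j$ for some $1\le j\le M$, then $\alpha/\zeta<625\,q^{-2j}$.
\end{itemize}
\end{lemma}

\begin{proof}
For $1\le i\le M$ put $\ell_i:=\nm{y_i}/\mu_i$ and $e_i:=m_i[\ell_i-\bar a]_+^2/n$. Put $e_0:=0$ and $E:=\sum_ie_i$. Both $\nm{y_i/\mu_i}$ and $\nm{y_i/\mu_i-\bar au_i}$ are at least $[\ell_i-\bar a]_+$. Hence \eqref{eq:L2}, \eqref{eq:L3}, and $\kappa^2\ge1/n$ give, for $0\le i\le M$,
\[
P_i\ge e_i\qquad\text{and}\qquad P_i\ge G(q^ia_i-q^{i+1}a_{i+1})-(1-q)Hm_i+e_i.
\]
Fix $1\le j\le M$. Use the first inequality for $i\ge j$ and the second, which telescopes, for $i<j$. Since $(1-q)\sum_{i<j}m_i\le(1-q^j)\alpha+q^{-j}\zeta$, we obtain
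\[
\sum_{i=0}^MP_i\ge G\bar a(\alpha-\zeta)-Gq^ja_j-H(1-q^j)\alpha-Hq^{-j}\zeta+E.
\]
Substituting this into \eqref{eq:r} cancels the term $V\alpha$:
\[
r+E\le n^2\sqrt{\alpha\zeta}+(G\bar a+Hq^{-j})\zeta-Hq^j\alpha+Gq^ja_j.
\]
With $G\bar a\le30n^2$ and $n^2\le H\le177n^2$, this yields
\begin{equation}\label{eq:key}
r+E\le n^2\big(\sqrt{\alpha\zeta}+207q^{-j}\zeta-q^j\alpha\big)+6nq^j|a_j|.
\end{equation}

(a) Both $\sqrt{\alpha\zeta}$ and $q^{-j}\zeta$ are at most $m_j$, and $q^j|a_j|\le m_j\ell_j$. So \eqref{eq:key} gives $r+E\le m_j(208n^2+6n\ell_j)$.

Let $m_k=\min_{0\le i\le M}m_i$. Choose $\lceil n/50\rceil$ consecutive indices in $\{1,\dots,M\}$, all within distance $\lceil n/50\rceil\le n/40$ of $k$. Among them, let $j$ minimize $\ell_j$, and put $X:=[\ell_j-5n]_+$. Then $m_j\le q^{-n/40}m_k\le3m_k$ and $E\ge m_kX^2/50$. Therefore
\[
r+\tfrac12E\le m_k\big(714n^2+18nX-X^2/100\big)\le8814\,n^2m_k\le\theta m_k.
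\]
This proves the first claim. Since $r>0$, it also gives $e_i\le2\theta m_i$. Hence $\ell_i\le5n+\sqrt{2\theta n}\le R$.

(b) Here $6nq^j|a_j|\le6nm_j\le n^2m_j/2$. Put $Y:=q^{-j}\sqrt{\zeta/\alpha}$ and divide \eqref{eq:key} by $n^2q^j\alpha$. We get $0<Y+208Y^2-1/2$, so $Y>1/25$.
\end{proof}

\begin{lemma}\label{le:sc}
The function $b_U$ is a $6\theta$-self-concordant barrier with positive definite Hessian.
\end{lemma}

\begin{proof}
Dots denote derivatives along an arbitrary line through $z\in\Kc_U$. Put $p_1:=\dot\alpha/\alpha$, $p_2:=\dot\zeta/\zeta$, $p_3:=\dot r/r$, and $\sigma:=(p_1^2+p_2^2+p_3^2)^{1/2}$. Each $\dot m_i/m_i$ is a convex combination of $p_1$ and $p_2$, so $|\dot m_i/m_i|\le\sigma$.

Write \eqref{eq:Pi} as $P_i=m_i\Psi(v)$ with $v:=(a_i,a_{i+1},y_i^\perp,y_{i+1}^\perp)/\mu_i$. The function $\Psi$ is $\Phi$ plus a convex quadratic, so it is standard self-concordant. Since $m_i$ and $m_iv$ are linear in $z$, we have $\ddot v=-2(\dot m_i/m_i)\dot v$. It follows that
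\[
\ddot P_i=m_i\nabla^2\Psi(v)[\dot v,\dot v],\qquad\dddot P_i=m_i\nabla^3\Psi(v)[\dot v,\dot v,\dot v]-3\frac{\dot m_i}{m_i}\ddot P_i.
\]
Hence $|\dddot P_i|\le2m_i^{-1/2}\ddot P_i^{3/2}+3\sigma\ddot P_i$. For $\gamma:=\sqrt{\alpha\zeta}$, direct differentiation gives
\[
\ddot\gamma=-\tfrac14\gamma(p_1-p_2)^2,\qquad\dddot\gamma=-\tfrac32(p_1+p_2)\ddot\gamma,
\]
so $|\dddot\gamma|\le3\sigma|\ddot\gamma|$.

Put $Q:=-\theta\ddot r/r=(\theta/r)\big(n^2|\ddot\gamma|+\sum_i\ddot P_i\big)$. By Lemma~\ref{le:key}(a),
\[
\frac{\theta|\dddot r|}r\le2\sum_i\Big(\frac r{\theta m_i}\Big)^{1/2}\Big(\frac{\theta\ddot P_i}r\Big)^{3/2}+3\sigma Q\le2Q^{3/2}+3\sigma Q.
\]
The function $b:=b_U/2$ satisfies
\[
\ddot b=Q+\theta\sigma^2,\qquad\dddot b=-\theta\dddot r/r-3p_3Q-2\theta(p_1^3+p_2^3+p_3^3).
\]
Consequently,
\[
|\dddot b|\le2Q^{3/2}+2\theta\sigma^3+6\sigma Q\le(2+6\theta^{-1/2})\,\ddot b^{3/2}\le2\sqrt2\,\ddot b^{3/2}.
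\]
This is the inequality $|\dddot b_U|\le2\ddot b_U^{3/2}$. Also $\dot b_U^2=4\theta^2(p_1+p_2+p_3)^2\le12\theta^2\sigma^2\le6\theta\ddot b_U$.

Since $r\le\theta(\alpha+\zeta)$, the product $\alpha\zeta r$ tends to zero at every boundary point of $\Kc_U$. So $b_U$ is closed. By Lemma~\ref{le:key}(a), $\Kc_U$ contains no line, so the Hessian is positive definite.
\end{proof}

\subsection{Proof of Proposition~\ref{pr:hard}: The hard family}

\emph{Step 1: Parts (a) and (b).}
Lemmas~\ref{le:key} and~\ref{le:sc} give the barrier property and (a). Each $P_i$ is nonnegative and vanishes at $z^0$, so $\nabla P_i(z^0)=0$. Thus $r(z^0)=V+n^2$ and $\nabla r(z^0)=(V+n^2/2,\,n^2/2,\,0)$. This gives the stated form of $\nabla b_U(z^0)$.

Put $v_U:=(1,0,\bar au_1,\dots,\bar au_M)$. At $z^0+sv_U$ with $s\ge0$, we have $a_i=s\bar a$ and $y_i^\perp=0$ for all $0\le i\le M+1$. Since $s\le\mu_i$ and $\Phi(0,0)=0$, convexity gives $P_i\le q^is\,\Phi(\bar a,\bar a)=q^i(1-q)Vs$. Hence $\sum_iP_i\le Vs$ and $r>0$.

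\emph{Step 2: A simulated run.}
Fix the internal randomness of the method. By Lemma~\ref{le:key}(a), every $\Kc_U$ lies in the closed cone
\[
\Cc:=\{z:\ \alpha\ge0,\ \zeta\ge0,\ \nm{y_i}\le R\mu_i\text{ for }1\le i\le M\},
\]
which does not depend on $U$. Let $U^k$ be obtained from $U$ by replacing $u_i$ by $0$ for $k<i<M+1-k$. Define $b_{U^k}$ by the same formulas as $b_U$ on $\Cc$, and as $+\infty$ outside $\Cc$.

Run the method, answering its $k$th query with $b_{U^k}$. If the method is undefined on some answers, extend it in any fixed way. Let $Z_1,\dots,Z_N$ be the queried subspaces, and let $Z_{N+1}$ be the span of the output. Then $Z_k$ is independent of the vectors $u_i$ with $k\le i\le M+1-k$.

For a fixed unit vector $e\in\R^d$, Hoeffding's inequality gives $\Pr(|\ip{u_i,e}|>t)\le2\exp(-dt^2/2)$. Apply it with $t=1/(4R\sqrt w)$ to an orthonormal basis of $\{y_i:z\in Z_k\}$, for each pair $(k,i)$ as above. There are at most $wM^2$ basis vectors in all. By the choice of $d$, with probability at least $3/4$,
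\begin{equation}\label{eq:blind}
|\ip{u_i,y_i}|\le\frac{\nm{y_i}}{4R}\qquad\text{for all }1\le k\le N+1,\ z\in Z_k,\ k\le i\le M+1-k.
\end{equation}

\emph{Step 3: The simulated run is the true run.}
Assume \eqref{eq:blind}, and let $0\ne z\in Z_k$ with $k\le N$. We claim that $b_U$ and $b_{U^k}$ have the same germ at $z$. If $z\notin\Cc$, both equal $+\infty$ near $z$.

If $z\in\Cc$, then $\alpha+\zeta>0$, so all $\mu_i$ are positive. The links $P_i$ with $i<k$ or $i>M-k$ involve only vectors common to $U$ and $U^k$. For $k\le i\le M-k$, \eqref{eq:blind} and $\mu_{i+1}\le q^{-2}\mu_i$ give
\[
\kappa|a_i|+|a_{i+1}|\le\tfrac14(\kappa+q^{-2})\mu_i<\mu_i.
\]
This holds for both $U$ and $U^k$, and the strict inequality persists near $z$. By \eqref{eq:L1}, at all nearby points with $\alpha,\zeta>0$, both versions of $P_i$ equal
\[
m_i\big(\kappa^2\nm{y_i}^2+\nm{y_{i+1}}^2\big)/\mu_i^2.
\]
This proves the claim. By induction on $k$, the two runs coincide.

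\emph{Step 4: The output.}
Suppose that the output $z$ lies in $\Kc_U$. Since $N+1\le M-N$, \eqref{eq:blind} gives $|a_{N+1}|\le\mu_{N+1}$. By Lemma~\ref{le:key}(b),
\[
\ln(\alpha/\zeta)<\ln625+68(N+1)/n<7+68N/n.
\]
Averaging over the internal randomness proves (c).\qed

\subsection{Proof of Theorem~\ref{th:minimax}: The complexity of \eqref{eq:prob}}\label{ap:minimax}

\emph{Step 1: Upper bound.}
If $L\le\Delta$, then $L\le\sqrt{\Delta L}$, and Theorem~\ref{th:upper} with \eqref{eq:h1} gives the result.

Otherwise, use damped steps. Let $\bar y$ minimize \eqref{eq:model} for $s=0$, and put $\lambda:=\nm{\bar y-x}_x$. By \cite{TKC15}, moving to $x+(\bar y-x)/(1+\lambda)$ decreases $F$ by at least $\lambda-\ln(1+\lambda)$. So $\lambda\le1/8$ occurs within $O(\Delta)$ steps. Then $\bar y$ is centered at $0$ by Lemma~\ref{le:test}(a), and Stage 3 applies.

\emph{Step 2: A hard function.}
Let $\Lambda\ge18$ and $A:=e^\Lambda$. Given a method with $N$ calls, take the family of Proposition~\ref{pr:hard} with $w=1$. Put $g:=0$, $x:=(\alpha,y)$, $x^0:=(1,0)$, and
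\[
b(x):=b_U(\alpha,1,y),\qquad f(x):=b(x)+6\theta\alpha/A.
\]
By Proposition~\ref{pr:hard}(a), $f$ has bounded level sets. So it has a minimizer $x^\star=(\alpha^\star,y^\star)$, at which $\nabla b(x^\star)=-(6\theta/A,0)$. Applying \eqref{eq:S5} to $b$ at the points $x^\star$ and $x^0$ gives $\alpha^\star\le A+1$.

The concave function $r_U$ stays positive on the ray $z^0+\R_+v_U$, so $\ip{\nabla r_U,v_U}\ge0$ throughout $\Kc_U$. Differentiating $b$ at $x^\star$ along $(1,y_U)$ then gives $-6\theta/A\le-2\theta/\alpha^\star$. Thus
\[
A/3\le\alpha^\star\le A+1.
\]
By Proposition~\ref{pr:hard}(a) and (b),
\begin{equation}\label{eq:params}
\begin{gathered}
f(x^0)-f(x^\star)\le2\theta\ln\big(10^4(A+1)(A+2)\big)\le6\theta\Lambda,\\
\ip{\nabla f(x^0),x^0-x^\star}=(\theta_1-6\theta/A)(\alpha^\star-1)\le4\theta A.
\end{gathered}
\end{equation}
Since $f+2\theta\ln\alpha$ is convex and $\nabla f(x^\star)=0$,
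\[
f(x)-f(x^\star)\ge2\theta\big(\alpha/\alpha^\star-1-\ln(\alpha/\alpha^\star)\big).
\]
The right-hand side exceeds $1$ when $\alpha\le\alpha^\star/2$. Hence every $1$-solution has $\ln\alpha>\Lambda-\ln6$.

A call to $f$ can be answered by one query to $b_U$. If the method succeeds with probability at least $1/2$ for every $U$, then success and \eqref{eq:slow} occur together with positive probability. So $7+68N/n>\Lambda-\ln6$, and therefore
\begin{equation}\label{eq:Nlow}
N\ge n\Lambda/136.
\end{equation}

\emph{Step 3: Choice of parameters.}
Put $c_1:=10^{-5}e^{-18}$ and $\Delta_0:=18\cdot200^2/c_1$. For $\Delta\ge\Delta_0$ choose
\[
\Lambda:=\min\big\{18+\ln(B/\Delta),\ c_1\Delta/200^2\big\},\qquad n:=\big\lfloor\sqrt{c_1\Delta/\Lambda}\big\rfloor.
\]
Then $\Lambda\ge18$, $n\ge200$, and $\theta\le e^{-18}\Delta/(10\Lambda)$. It follows that $6\theta\Lambda\le\Delta$ and $4\theta A\le B$. By \eqref{eq:params}, the instances satisfy \eqref{eq:class}. By \eqref{eq:Nlow},
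\[
\Nc(\Delta,B,\eps)\ge\sqrt{c_1\Delta\Lambda}/272=\Omega\big(\min\{\Delta,\sqrt{\Delta L}\}\big).
\]

\emph{Step 4: The term $\ln\ln(1/\eps)$.}
Bounds of this type go back to \cite[Section 8.1]{NY}; see also \cite{ASS}. We give a proof in our model.

Fix a smooth function $\chi$ supported in $(-1,1)$ with $\chi(t)=t$ for $|t|\le1/2$. Let $\rho_1\in(0,1/32]$ be a small absolute constant, and put $\rho_{j+1}:=\rho_j^4$. Draw $\delta_j$ independently and uniformly from $[0,\rho_j^3]$. Put $s_k:=\sum_{j\le k}\delta_j$, with $s_0=0$, and
\[
f_k(x):=\frac{x^2}2-\sum_{j=1}^k\delta_j\rho_j\,\chi\Big(\frac{x-s_{j-1}}{\rho_j}\Big),\qquad x\in\R.
\]
Then $|f_k''-1|=O(\rho_1^2)$ and $|f_k'''|=O(\rho_1)$. For small $\rho_1$, we have $1/2\le f_k''\le2$ and $|f_k'''|\le1/2$, so $f_k$ is standard self-concordant. Since $|s_k-s_{j-1}|\le2\rho_j^3\le\rho_j/2$ for $j\le k$, we have $f_k'(s_k)=0$. With $x^0=0$ and $g=0$, both left-hand sides in \eqref{eq:class} are at most $2s_k^2\le1$.

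Given a method with $N$ calls, take $f:=f_{N+1}$. Simulate the method, answering its $k$th call with $f_k$. Its $k$th point $x^k$ is independent of $\delta_k$, where the output counts as $x^{N+1}$. Therefore
\[
\Pr\big(|x^k-s_k|\le2\rho_{k+1}\big)\le4\rho_{k+1}/\rho_k^3=4\rho_k.
\]
With probability at least $1-8\rho_1\ge3/4$, none of these events occurs. Since $f-f_k$ is supported within distance $2\rho_{k+1}$ of $s_k$, the simulated run is then the true run. Its output has error greater than $\rho_{N+2}^2=\rho_1^{2\cdot4^{N+1}}$. Hence $\Nc(\Delta,B,\eps)=\Omega(\ln\ln(1/\eps))$ for $\eps\le\eps_0$.

For $\Delta<\Delta_0$, this bound alone proves the lower estimate. For $\Delta\ge\Delta_0$, we average it with the bound of Step 3.\qed

\subsection{Proof of Theorem~\ref{th:barrier}: The complexity of barrier methods}\label{ap:barrier}

\emph{Step 1: Lower bound.}
Put $n:=\lfloor\sqrt{\nu/10^5}\rfloor\ge200$. Given a method with $N$ calls of width $w$, take the family of Proposition~\ref{pr:hard} and define
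\[
b(\zeta,y):=b_U(1,\zeta,y)-\theta_2\ln(2-\zeta).
\]
This is a barrier with parameter $6\theta+\theta_2\le10\theta\le\nu$, and its domain is bounded. By Proposition~\ref{pr:hard}(b), its analytic center is $(1,0)$ for every $U$. Take $\zeta$ as the objective. Its value at the center is $1$. Its infimum is $0$, as the points $(z^0+sv_U)/(1+s)$ show.

A call of width $w$ to $b$ can be answered by one query of the kind in Proposition~\ref{pr:hard}(c). Success means that the output is feasible and has $\zeta\le\eps$. Success and \eqref{eq:slow} occur together with positive probability, so $\ln(1/\eps)<7+68N/n$. For $\eps\le e^{-14}$, this gives $N\ge n\ln(1/\eps)/136$. Only values of $N$ below this bound have to be excluded, so the dimension is polynomial as stated.

\emph{Step 2: Upper bound.}
This part is classical \cite{NN}. We derive it from Theorem~\ref{th:upper} to show that our normalization needs no $\ln\nu$ term.

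Let $x(t)$ minimize $b+t\ip{c,\cdot}$, and put $e(t):=\ip{c,x(t)}-c^\star$. Then $e(0)=1$, and $e(t)\le\nu/t$ by \eqref{eq:S5}. Let $t'<t''$ be consecutive terms of the sequence $0,\nu,2\nu,4\nu,\dots$. Run Stage 2 with
\[
f:=b+t''\ip{c,\cdot},\qquad g:=0,\qquad h:=-(t''-t')\ip{c,\cdot},
\]
starting from the result of the previous run, or from $x^0$ in the first run. Here $x_1^*=x(t')$ and $x^\star=x(t'')$. Since $x_1^*$ minimizes $F+h$,
\[
F(x_1^*)-F^\star\le h(x^\star)-h(x_1^*)\le(t''-t')\,e(t')\le\nu.
\]
So Theorem~\ref{th:upper} applies with $\Delta=B=\nu$, and each run costs $O(\sqrt\nu)$ calls.

After $O(\ln(1/\eps))$ runs, we have $t\ge2\nu/\eps$ and a point $x$ with $\nm{x-x(t)}_{x(t)}\le1/20$. Both $x$ and $2x(t)-x$ lie in $\dom b$. Hence $\ip{c,x}-c^\star\le2e(t)\le\eps$.\qed

\begin{thebibliography}{99}
\bibitem{AGV} X.~Allamigeon, S.~Gaubert, and N.~Vandame, \emph{No self-concordant barrier interior point method is strongly polynomial}, in Proc. STOC, 2022; arXiv:2201.02186.
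\bibitem{ASS} Y.~Arjevani, O.~Shamir, and R.~Shiff, \emph{Oracle complexity of second-order methods for smooth convex optimization}, Math. Program., 178 (2019); arXiv:1705.07260.
\bibitem{CDHS} Y.~Carmon, J.~C.~Duchi, O.~Hinder, and A.~Sidford, \emph{Lower bounds for finding stationary points I}, Math. Program., 184 (2020).
\bibitem{DN} P.~Dvurechensky and Yu.~Nesterov, \emph{Improved global performance guarantees of second-order methods in convex minimization}, arXiv:2408.11022, 2024. Earlier version: CORE Discussion Paper 2018/32.
\bibitem{NY} A.~Nemirovsky and D.~Yudin, \emph{Problem Complexity and Method Efficiency in Optimization}, Wiley, 1983.
\bibitem{Nes} Yu.~Nesterov, \emph{Introductory Lectures on Convex Optimization}, Kluwer, 2004.
\bibitem{NN08} Yu.~Nesterov and A.~Nemirovski, \emph{Primal central paths and Riemannian distances for convex sets}, Found. Comput. Math., 8 (2008).
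\bibitem{NN} Yu.~Nesterov and A.~Nemirovskii, \emph{Interior-Point Polynomial Algorithms in Convex Programming}, SIAM, 1994.
\bibitem{NT} Yu.~Nesterov and M.~J.~Todd, \emph{On the Riemannian geometry defined by self-concordant barriers and interior-point methods}, Found. Comput. Math., 2 (2002), pp.~333--361.
\bibitem{TKC14} Q.~Tran-Dinh, A.~Kyrillidis, and V.~Cevher, \emph{An inexact proximal path-following algorithm for constrained convex minimization}, SIAM J. Optim., 24 (2014); arXiv:1311.1756.
\bibitem{TKC15} Q.~Tran-Dinh, A.~Kyrillidis, and V.~Cevher, \emph{Composite self-concordant minimization}, J. Mach. Learn. Res., 16 (2015); arXiv:1308.2867.
\bibitem{TLT} Q.~Tran-Dinh, L.~Liang, and K.-C.~Toh, \emph{A new homotopy proximal variable-metric framework for composite convex minimization}, arXiv:1812.05243, 2018.
\bibitem{WS} B.~Woodworth and N.~Srebro, \emph{Tight complexity bounds for optimizing composite objectives}, in Advances in Neural Information Processing Systems 29, 2016.
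\end{thebibliography}

\end{document}
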